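\documentclass[11pt]{article}
\usepackage[top=2cm,bottom=2cm,left=2cm,right=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{The logarithmic partner of the percolation stress tensor:\\ a proof that $b=-5$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Starting from the spin field of critical site percolation on the triangular lattice, we construct the stress tensor $T$ and its logarithmic partner $t$. All mixed correlation functions of these fields, their conjugates and the spin field have scaling limits. The limits obey the Ward identities and transformation rules of a logarithmic conformal field theory with central charge zero, and $\la T(z)t(w)\ra=b(z-w)^{-4}$ with $b=-5$. This is the value predicted by Vasseur, Gainutdinov, Jacobsen and Saleur; it differs from the boundary value $-5/8$. Every spin-two field obtained by smearing a product of spin fields gives the same $b$. We compute it from the law of the first collision among four interfaces explored simultaneously.
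\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

In an ordinary conformal field theory (CFT) with central charge $c$, the stress tensor $T$ enters the product of two primary fields of weight $h$ with coefficient $2h/c$. Critical percolation has $c=0$, and its spin field $\psi$ has $h=5/96$, so this rule cannot apply. Gurarie \cite{Gur99} and Gurarie and Ludwig \cite{GL02} proposed that at $c=0$ the stress tensor acquires a \emph{logarithmic partner} $t$; see also \cite{Car13}. In the bulk, the proposal reads
\begin{equation}\label{eq:OPE}
\psi(y)\psi(0)=|y|^{-4h}\Big(1+\frac hb\,y^2\big(t(0)+\log|y|^2\;T(0)\big)+\cdots\Big),
\qquad \la T(z)t(0)\ra=\frac{b}{z^4}.
\end{equation}
The number $b$ takes over the role of the central charge and is the basic invariant of such a theory.

For fields on the boundary, percolation has $b=-5/8$. This value was found algebraically \cite{MR07}, appears in representations formed by SLE martingales \cite{Kyt09}, and was measured numerically \cite{DJS10}. The bulk problem is harder, because the holomorphic and antiholomorphic sectors do not decouple. From numerical diagonalization and a formal $Q\to1$ limit of the Potts model, Vasseur, Gainutdinov, Jacobsen and Saleur \cite{VGJS12} concluded that the bulk value is different, namely $b=-5$.

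On the mathematical side, Camia \cite{Cam} used conformal invariance \cite{Smi01,CN06} to construct the correlation functions of $\psi$. Camia and Feng found logarithms in them \cite{CFa,CFb}. They then constructed a logarithmic pair of dimension $5/4$, the energy field and its partner \cite{CF25}, in agreement with \cite{VJS12}. Exact expressions have also been obtained for the boundary four-point connectivities \cite{Cai26} and for certain bulk correlation functions \cite{ACSW,CJSW}. As far as we know, the bulk field $t$ has not been constructed and the value $b=-5$ has not been proved.

\subsection{New contributions and future directions}

We define $T$ and $t$ by explicit quadratic expressions in the lattice spin field and prove that
\begin{itemize}
\item all mixed correlation functions of $\psi,T,\bar T,t,\bar t$ converge, in the plane and in simply connected domains;
\item $T$ generates conformal transformations, with central charge zero;
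\item under a conformal map, $t$ picks up a logarithmic multiple of $T$ and a Schwarzian derivative;
\item the coefficient of the Schwarzian is $b/6$ with $b=-5$, whichever product of spin fields is used to build the partner.
\end{itemize}
The terms we need are of order $|y|^2$. They are hidden behind the larger terms of order $|y|^{5/4}$ studied in \cite{CF25} and emerge only through cancellations, so arm estimates and couplings alone do not reach them. We obtain the cancellation, and the exact coefficient, from a diffusion of four points on a circle.

Several ingredients come from earlier work. Lemma~\ref{lem:decouple} uses the decomposition over scales of \cite{CFa,CFb}. The link between simultaneous radial growth and Dyson's Brownian motion is due to Cardy \cite{Car03} and was developed in \cite{Zha20,HL21}. The Schwarzian martingale used for two marked points belongs to the family in \cite{BB03}. Deriving Ward identities from a small rotating hole is an idea of Doyon, Riva and Cardy \cite{DRC06}; see also \cite{Doy13}.

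Like the partner of the energy field in \cite{CF25}, our fields have a cutoff that is removed after the lattice spacing, and we prove convergence of their correlation functions only. We do not compute the constant $C_0$ in \eqref{eq:two}. The Jordan cell of rank three predicted at dimension four \cite{HS22} is not treated here.

\subsection{Definitions and main results}

Color the hexagons dual to the triangular lattice of mesh $a$ black or white, independently and with equal probability. Let $\Omega$ be the plane or a simply connected domain; in the latter case, hexagons outside $\Omega$ are white. Give each black cluster an independent uniform sign. Let $S(z)$ be the sign of the cluster containing $z$, and $0$ if $z$ is white. Thus $\E[S(z_1)\cdots S(z_m)]$ is the probability that all the $z_i$ are black and every cluster contains an even number of them.

Let $\pi_a$ be the probability of a black arm from a given hexagon to distance one, and put $\psi_a=\mathrm{const}\cdot\pi_a^{-1}S$. By \cite{Cam}, the correlation functions of $\psi_a$ at distinct points converge as $a\to0$. Their limits $\la\psi(z_1)\cdots\psi(z_m)\ra_\Omega$ are conformally covariant, with a factor $|g'(z_i)|^{2h}$ at each point. We choose the constant so that $\la\psi(z)\psi(w)\ra_\C=|z-w|^{-4h}$. Throughout,
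\[
h=\frac5{96},\qquad b=-5,\qquad \{g,z\}=\frac{g'''(z)}{g'(z)}-\frac32\Big(\frac{g''(z)}{g'(z)}\Big)^2 .
\]

\paragraph{The stress tensor $T$ and its partner $t$.}
Fix a smooth, real, radial function $\chi$ with integral one and compact support in $\{0<|y|<1\}$. For $\delta>0$, let
\begin{equation}\label{eq:V}
V_a^\delta(z)=\int\chi(y)\,\frac{|\delta y|^{4h}}{(\delta y)^2}\,\psi_a(z)\psi_a(z+\delta y)\,\ud^2y .
\end{equation}
This field measures the quadrupole anisotropy of the connections from $z$ at scale $\delta$. Define
\begin{equation}\label{eq:Tt}
W_a^\delta=-96\,V_a^\delta,\qquad
T_a^\delta=\frac{W_a^{2\delta}-W_a^\delta}{\log4},\qquad
t_a^\delta=W_a^\delta-\log(\delta^2)\,T_a^\delta .
\end{equation}
Bars denote complex conjugates, and $\psi_a^\delta$ means $\psi_a$.

\begin{theorem}\label{thm:main}
Let $X_1,\dots,X_n\in\{\psi,T,\bar T,t,\bar t\}$ and let $z_1,\dots,z_n\in\Omega$ be distinct.
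\begin{enumerate}
\item The limit
\[
\la X_1(z_1)\cdots X_n(z_n)\ra_\Omega:=\lim_{\delta_1,\dots,\delta_n\to0}\ \lim_{a\to0}\ \E\Big[\prod_{i}(X_i)_a^{\delta_i}(z_i)\Big]
\]
exists and is continuous in the points.
\item Let $g:\Omega\to\Omega'$ be conformal, or a M\"obius map finite at the $z_i$ if $\Omega=\Omega'=\C$. Then the correlation function in $\Omega$ equals the one in $\Omega'$ obtained by the substitutions
\begin{equation}\label{eq:cov}
\begin{gathered}
\psi(z)\mapsto|g'(z)|^{2h}\psi(g(z)),\qquad T(z)\mapsto g'(z)^2\,T(g(z)),\\
t(z)\mapsto g'(z)^2\Big(t(g(z))+\log|g'(z)|^2\;T(g(z))\Big)+\frac b6\{g,z\},
\end{gathered}
\end{equation}
and their complex conjugates.
\item In the plane, as distributions away from coinciding points,
\begin{equation}\label{eq:ward}
\Big\la T(z)\prod_iX_i(z_i)\Big\ra=\sum_i\Big\la\cL_zX_i(z_i)\prod_{j\ne i}X_j(z_j)\Big\ra ,
\end{equation}
where
\begin{gather*}
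\cL_z\psi(w)=\frac{h\,\psi(w)}{(z-w)^2}+\frac{\partial\psi(w)}{z-w},\qquad
\cL_zT(w)=\frac{2T(w)}{(z-w)^2}+\frac{\partial T(w)}{z-w},\qquad
\cL_z\bar T(w)=\frac{\partial\bar T(w)}{z-w},\\
\cL_zt(w)=\frac{b}{(z-w)^4}+\frac{2t(w)+T(w)}{(z-w)^2}+\frac{\partial t(w)}{z-w},\qquad
\cL_z\bar t(w)=\frac{\bar T(w)}{(z-w)^2}+\frac{\partial\bar t(w)}{z-w}.
\end{gather*}
\end{enumerate}
\end{theorem}

\begin{remark}
The value of $b$ does not depend on a choice of normalization. The Ward identity for $\psi$ fixes the normalization of $T$, and hence forces the factor $-96$ in \eqref{eq:Tt}. The coefficient of the logarithm in \eqref{eq:cov} then fixes the normalization of $t$. Adding a multiple of $T$ to $t$ leaves $b$ unchanged.
\end{remark}

\begin{corollary}
There is a constant $C_0$, depending on $\chi$, such that in the plane
\begin{equation}\label{eq:two}
\la T(z)T(w)\ra=0,\qquad
\la T(z)t(w)\ra=\frac{-5}{(z-w)^4},\qquad
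\la t(z)t(w)\ra=\frac{C_0+10\log|z-w|^2}{(z-w)^4}.
\end{equation}
If $g$ maps $\Omega$ conformally onto a disk, then $\la t(z)\ra_\Omega=-\frac56\{g,z\}$.
\end{corollary}

\begin{proof}
By rotation invariance, $T$ and $t$ have mean zero in the plane and at the center of a disk. The first two formulas now follow from \eqref{eq:ward}. For the third, apply \eqref{eq:cov} to the affine map sending $(w,z)$ to $(0,1)$. For the last claim, apply \eqref{eq:cov} after composing $g$ with a M\"obius map that sends $g(z)$ to the center; this does not change the Schwarzian.
\end{proof}

\paragraph{Other spin-two fields.}
Let $m\ge2$ be even and set $y_1=0$. Let $f(y_2,\dots,y_m)$ be smooth, with compact support in the set where $y_1,\dots,y_m$ are distinct points of the unit disk. Assume that $f(e^{i\alpha}y)=e^{-2i\alpha}f(y)$ for all real $\alpha$. Define
\begin{equation}\label{eq:O}
O^\delta(z)=\delta^{2hm-2}\int f(y)\prod_{i=1}^m\psi(z+\delta y_i)\,\ud y,\qquad
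\mu(O)=\int f(y)\sum_{i=2}^m\big(y_i^3\partial_{y_i}+3hy_i^2\big)\Big\la\prod_{j=1}^m\psi(y_j)\Big\ra_\C\ud y,
\end{equation}
with derivatives in the sense of distributions. The field \eqref{eq:V} is an example, and $\mu(V)=-2h+3h=h$.

\begin{theorem}\label{thm:univ}
There is $\gamma>0$ such that, for every such $O$, there is a field $\hat O$ with
\begin{equation}\label{eq:univ}
O^\delta(z)=\frac{\mu(O)}{b}\log(\delta^2)\,T(z)+\hat O(z)+\mathcal O(\delta^\gamma)
\end{equation}
inside all the correlation functions above. The difference $\hat O-\frac{\mu(O)}b\,t$ transforms as a quadratic differential, with no logarithmic or Schwarzian term.
\end{theorem}

For $O=V$, this is the spin-two part of \eqref{eq:OPE}. In terms of connection probabilities alone, it gives
\[
\frac{\la V^\delta(z)\psi(z_1)\psi(z_2)\ra}{\la\psi(z_1)\psi(z_2)\ra}
=-\frac5{9216}\,\frac{(z_1-z_2)^2}{(z-z_1)^2(z-z_2)^2}\,\log(\delta^2)+\mathcal O(1).
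\]

We close with an informal account of the logarithm. Put $V^\delta$ at the center of a disk with four marked boundary points, and ask how it correlates with the crossing event. Grow the four interfaces until two of them collide, which decides the crossing. If the conformal radius is then $e^{-u}$, the conditional mean of $V^\delta$ has size $e^{2u}$. Survival until time $u$ costs $e^{-5u/4}$, and the random winding of the interfaces damps a spin-two quantity by a further $e^{-3u/4}$. The three factors cancel, so all scales between $\delta$ and $1$ contribute equally. Their common contribution determines $b$.

\section{Preliminary results}

We write $B_r(z)$ for the open disk of radius $r$ around $z$, and $B_r=B_r(0)$. Constants $c,C$ may change from line to line and may depend on test functions.

\subsection{Percolation interfaces in marked domains}

A \emph{marked domain} $\bD$ is a simply connected domain $D\ne\C$ with an even number $N\ge0$ of marked prime ends, whose boundary arcs are alternately black and white. If $N=0$, the boundary has a single color. Each black arc counts as connected. Percolation interfaces link the marked points in pairs.

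Given $y_1,\dots,y_m\in D$, call a configuration \emph{admissible} if these points are black and every cluster that meets no black arc contains an even number of them. The \emph{outcome} of an admissible configuration is the partition of the black arcs into clusters, together with the parity of the number of points in each of these clusters. We write $[\psi(y_1)\cdots\psi(y_m)]_\bD$ for the vector of scaling limits of the probabilities of all outcomes, normalized like $\psi_a$ at each point. For $m=0$ this is a probability vector $\bP=[1]_\bD$. If $K\subset D$ is a smooth closed Jordan domain, $[K]_\bD$ denotes the limiting law of the outcome when $K$ is painted white. Vectors are measured in the $\ell^1$ norm.

We use the following standard facts.
\begin{enumerate}
\item[(P1)] \emph{Convergence.} These limits exist, also along lattice domains converging in the Carath\'eodory sense. They are continuous in the data and conformally covariant. When two adjacent marked points merge, they are linked with probability tending to one, and the vector tends to that of the domain without them. If the $y_i$ are at distance at least $d$ from each other and from $\partial D$, the norm is at most $C_md^{-2hm}$.
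\item[(P2)] \emph{Markov property.} Suppose that we reveal the configuration step by step, leaving an unexplored marked domain $\bD'$ that contains the insertions. Then $[\,\cdot\,]_\bD=\E\big[\Gamma[\,\cdot\,]_{\bD'}\big]$. Here $\Gamma$ sends each outcome in $\bD'$ to the resulting outcome in $\bD$, or discards it, and so has norm at most one.
\item[(P3)] \emph{Arm exponents} \cite{SW01}. Four interfaces cross $B_R\setminus B_r$ with probability $(r/R)^{5/4+o(1)}$, and six with probability $(r/R)^{35/12+o(1)}$. On one side of a smooth curve, the exponents for two and three arms of alternating colors are $1$ and $2$.
\item[(P4)] \emph{SLE} \cite{Smi01,CN07,LSW01}. An interface started at a marked point is a radial $\mathrm{SLE}_6$ towards an interior point, until it separates that point from another marked point.
\end{enumerate}
For $m=0$, (P1) is part of the convergence of percolation interfaces \cite{Smi01,CN06,CN07}. The marked arcs do not affect the treatment of the points $y_i$ in \cite{Cam}. Indeed, the measures conditioned on a black arm from $y_i$, and on one from a small disk around $y_i$, can be coupled to agree outside a small common black circuit with high probability \cite[Lemma~2.1]{Cam}. The outcome depends only on the exterior of these circuits. Points may therefore be replaced by small disks, at the price of the one-arm ratio limits of \cite{GPS13}. Property (P2) is exact on the lattice and passes to the limit by (P1).

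To \emph{explore the annulus} $B_R\setminus B_r$, we reveal the exterior of $B_R$ and follow every interface from $\partial B_R$ until it returns or hits $B_r$. We then reveal everything outside the unexplored component containing $B_r$. That component is a marked domain with one marked point for each interface crossing the annulus.

A \emph{state of scale $\delta$ at $z$} is a superposition $X$, with respect to a finite complex measure, of the insertions above. We require them to lie in $B_\delta(z)$, with the points of each product at mutual distances at least $c\delta$. Put
\[
\|X\|_r=\sup\big\{\|[X]_\bD\|:\ D\supset B_r(z)\big\},\qquad r\ge2\delta .
\]
The number of marked points in the supremum is arbitrary. If $X_i$ is a state at $z_i$ and the disks $B_{2r}(z_i)\subset\Omega$ are disjoint, then
\begin{equation}\label{eq:multi}
|\la X_1\cdots X_n\ra_\Omega|\le\prod_i\|X_i\|_r .
\end{equation}
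To see this, explore all the annuli $B_{2r}(z_i)\setminus B_r(z_i)$. The remaining domains are conditionally independent, and their outcomes determine whether all clusters are even. By \eqref{eq:multi}, convergence of each field in the norms $\|\cdot\|_r$ implies convergence of all mixed correlation functions.

\subsection{Two estimates on states}

The first lemma shows that four marked points are enough.

\begin{lemma}\label{lem:reduce}
Let $0<\beta<5/2$, and let $X$ be a state of scale $\delta$ at $0$ with $\|X\|_{2\delta}\le1$. Suppose that $\|[X]_\bD\|\le(\delta/r)^\beta$ whenever $N\le4$, $r\ge2\delta$ and $D\supset B_r$. Then $\|X\|_r\le C(\delta/r)^\beta$ for all $r\ge2\delta$.
\end{lemma}

\begin{proof}
We may assume $r\ge4\delta$. Explore $B_r\setminus B_{2^{-j}r}$ for $j=1,2,\dots$. Stop when at most four marked points remain, or at the last $j$ with $2^{-j}r\ge2\delta$. By (P3), step $j$ is reached with probability at most $C2^{-5j/2}$. If we stop at step $j$, for either reason, the vector in the remaining domain has norm at most $C(2^j\delta/r)^\beta$. Apply (P2) and sum over $j$.
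\end{proof}

\begin{lemma}\label{lem:decouple}
Let $m$ be even, let $y_1,\dots,y_m\in B_\delta$ have mutual distances at least $c\delta$, and put $X=\prod_i\psi(y_i)$. Then
\[
\big\|X-\la X\ra_\C\,1\big\|_r\le C\delta^{-2hm}(\delta/r)^{6/5}.
\]
\end{lemma}

\begin{proof}
Fix $\alpha\in(6/5,5/4)$ and work on the lattice. Put $r_j=2^{j+1}\delta$, and let $J$ be the first $j\ge1$ for which at most two interfaces cross $B_{r_j}\setminus B_{2\delta}$.

On $\{J=j\}$, at most one black cluster of $B_{r_j}$ joins $B_{2\delta}$ to $\partial B_{r_j}$. Hence the partition of the $y_i$ into clusters is determined inside $B_{r_j}$. Since $m$ is even, admissibility then means that the $y_i$ are black and all blocks of this partition are even. Let $A_j$ be the event that this holds and $J=j$. For $r_j\le r$, the event $A_j$ is the same in the plane and in any $D\supset B_r$.

The event $A_j$ requires a black arm at each $y_i$ and, if $j>1$, four interfaces across $B_{r_{j-1}}\setminus B_{2\delta}$. Its normalized probability is therefore at most $C\delta^{-2hm}2^{-\alpha j}$. The partition of the black arcs does not depend on the configuration in $B_{r_j}$ unless four interfaces cross $B_r\setminus B_{r_j}$. So the law of the outcome given $A_j$ is within $C(r_j/r)^\alpha$ of $\bP$.

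Each $j$ with $r_j\le r$ thus contributes an error of at most $C\delta^{-2hm}(\delta/r)^\alpha$. The same bound holds for the contribution of $\{r_J>r\}$, both in $\bD$ and in the plane. There are $\mathcal O(\log(r/\delta))$ terms.
\end{proof}

\subsection{A diffusion on the circle}\label{sec:diff}

Let $N\in\{2,4\}$, and consider a disk centered at $0$ with marked points at angles $\theta_1<\dots<\theta_N<\theta_1+2\pi$. The \emph{gaps} are the $N$ differences between cyclically consecutive angles. Write
\[
\zeta_j=e^{-i\theta_j},\qquad p_k=\sum_j\zeta_j^k,\qquad \bar\theta=\frac1N\sum_j\theta_j,\qquad
\Phi=\prod_{j<k}\sin^{1/3}\frac{\theta_k-\theta_j}2 .
\]
Let $\theta(u)$ be the diffusion with generator
\begin{equation}\label{eq:gen}
\cA=\frac1N\sum_j\Big(3\partial_{\theta_j}^2+\sum_{k\ne j}\cot\frac{\theta_k-\theta_j}2\;\partial_{\theta_k}\Big)
=\frac3N\,\Phi^{-2}\sum_j\partial_{\theta_j}\Phi^2\partial_{\theta_j},
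\end{equation}
stopped at the first time $\sigma$ at which a gap vanishes. The $j$th term of the first sum is the generator of radial $\mathrm{SLE}_6$ growing from the $j$th point. Under it, $\zeta_k$ moves with velocity $\zeta_k(\zeta_j+\zeta_k)/(\zeta_j-\zeta_k)$ for $k\ne j$. It follows that each $p_k$ has bounded drift, so the limit $\theta(\sigma)$ exists. It also follows that
\[
N(\cA+2)p_2=-8p_2-2p_1^2,\qquad N(\cA+2)p_1^2=-6p_2-4p_1^2 .
\]
Therefore
\begin{equation}\label{eq:q}
(\cA+2)q=-\frac{10}N\,p_2,\qquad\text{where } q=2p_2-p_1^2 .
\end{equation}

We say that $F(\theta)$ has \emph{spin two} if $\hat F=e^{2i\bar\theta}F$ depends only on the gaps. The process $\bar\theta(u)$ is a Brownian motion of variance $6u/N^2$, independent of the gaps. For a bounded stopping time $\tau$ of the gap process and bounded $F$ of spin two, we get
\begin{equation}\label{eq:com}
\E_\theta\big[e^{2\tau}F(\theta(\tau))\big]=e^{-2i\bar\theta}\,\E_\theta\big[e^{(2-12/N^2)\tau}\hat F(\theta(\tau))\big].
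\end{equation}
The exponent $2-12/N^2$ equals $-1$ for $N=2$ and $5/4$ for $N=4$.

For the rest of this section, $N=4$. By Cardy's formula \cite{Smi01}, the probability of the link pattern $12|34$ is
\[
P=C_*\int_0^\eta\frac{\ud x}{(x(1-x))^{2/3}},\qquad
\eta=\frac{(\zeta_2-\zeta_3)(\zeta_1-\zeta_4)}{(\zeta_1-\zeta_3)(\zeta_2-\zeta_4)},\qquad
C_*=\frac{\Gamma(2/3)}{\Gamma(1/3)^2}.
\]
It satisfies $\cA P=0$. Regard $P$ as a holomorphic function of the $\zeta_j$. M\"obius invariance gives $\sum_j\zeta_j^k\partial_{\zeta_j}P=0$ for $k=0,1,2$. Consequently
\begin{equation}\label{eq:sT}
\sT:=\sum_j\zeta_j^3\,\partial_{\zeta_j}P=\partial_{\zeta_1}P\,\prod_{k=2}^4(\zeta_1-\zeta_k)=4C_*\,e^{-2i\bar\theta}\,\Phi .
\end{equation}
In the last equality, the modulus comes from differentiating Cardy's formula and the phase from $\partial_{\theta_1}P>0$. Since $\partial_{\theta_j}=-i\zeta_j\partial_{\zeta_j}$, we also have
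\[
\sum_j\partial_{\theta_j}q\;\partial_{\theta_j}P=-\sum_j\zeta_j^2(4\zeta_j-2p_1)\,\partial_{\zeta_j}P=-4\sT.
\]
Together with \eqref{eq:q}, this gives
\begin{equation}\label{eq:qP}
(\cA+2)(qP)=-\frac52\,p_2P-6\,\sT .
\end{equation}

Integrals of functions of the gaps are taken over $0=\theta_1<\theta_2<\theta_3<\theta_4<2\pi$. Dyson's integral \cite{For10} states that the mean of $\prod_{j<k}|\zeta_j-\zeta_k|^{2\kappa}$ over the four-dimensional torus is $\Gamma(1+4\kappa)/\Gamma(1+\kappa)^4$. Taking $\kappa=1/2$ and $\kappa=2/3$, we find
\begin{equation}\label{eq:dyson}
\int\Phi^3=\frac{2\pi}3,\qquad \int\Phi^4=\frac{5\pi^3}{64\,\Gamma(2/3)^3},\qquad 4C_*\int\Phi^4=\frac{15\pi}{64}.
\end{equation}
For bounded $F$ of spin two, define
\[
\Lambda(F)=\frac{64}{15\pi}\int\hat F\,\Phi^3,\qquad
Q_uF(\theta)=\E_\theta\big[e^{2u}F(\theta(u));\,u<\sigma\big].
\]
Then $\Lambda(\sT)=1$.

A \emph{face} is a set on which exactly one gap vanishes. We parametrize it by the angles $0<\alpha<\beta<2\pi$ of the other two points, measured from the merged pair, and put
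\[
\omega(\alpha,\beta)=\sin^2\frac\alpha2\,\sin^2\frac\beta2\,\sin\frac{\beta-\alpha}2 .
\]
We need two elementary integrals:
\begin{equation}\label{eq:ints}
\begin{aligned}
\iint\omega&=\frac43\int_0^\pi\sin^2x\,(1-\cos x)^2\,\ud x=\frac{5\pi}6,\\
\iint2\cos\frac{\beta-\alpha}2\;\omega&=\frac14\int_0^{2\pi}(1-\cos\beta)\Big(1-\cos\beta-\frac\beta2\sin\beta\Big)\ud\beta=\frac{15\pi}{16}.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:diff}
Let $N=4$.
\begin{enumerate}
\item We have $Q_u\sT=\sT$ and $\Lambda(Q_uF)=\Lambda(F)$. For some $\gamma_0>0$,
\[
\|Q_uF-\Lambda(F)\sT\|_\infty\le Ce^{-\gamma_0u}\|F\|_\infty .
\]
\item Almost surely, $\theta(\sigma)$ lies on a face. If $G$ is a bounded spin-two function on the faces, then
\[
\Lambda\Big(\E_{\,\cdot}\big[e^{2\sigma}G(\theta(\sigma));\,\sigma\le u\big]\Big)=\frac{16u}{15\pi}\sum_{\mathrm{faces}}\iint\hat G\,\omega .
\]
\end{enumerate}
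\end{lemma}

\begin{proof}
The function $\Phi^3$ is a multiple of the determinant of the exponentials $e^{ik\theta_j}$ with $k=\pm\frac12,\pm\frac32$. Hence $\Delta\Phi^3=-5\Phi^3$, and
\[
\cA\Phi=\tfrac14\Phi^{-2}\Delta\Phi^3=-\tfrac54\Phi .
\]
As $\Phi$ is bounded and vanishes on the boundary, it is an eigenfunction of the killed gap semigroup with eigenvalue $e^{-5u/4}$. By \eqref{eq:gen}, that semigroup is symmetric with respect to the density $\Phi^2$. With \eqref{eq:com}, this proves the first two identities.

The Doob transform $\cA^*F=\Phi^{-1}(\cA+\frac54)(\Phi F)$ generates an elliptic diffusion on the open simplex of gaps, reversible for the density $\Phi^4$. Put $U=(1+\Phi^{1/2})/\Phi$, and let $d$ be the smallest gap. We have $\Phi\ge cd^2$. Differentiating towards the center of the simplex shows that $|\nabla\log\Phi|\ge c/d$ for small $d$. Therefore
\[
\cA\Phi^{1/2}=-\tfrac58\Phi^{1/2}-\tfrac3{16}\Phi^{1/2}|\nabla\log\Phi|^2\longrightarrow-\infty\qquad\text{as }d\to0 .
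\]
Thus $\cA^*U\le-U+C$, and $U\to\infty$ at the boundary. By the Foster--Lyapunov criterion \cite[Theorem~6.1]{MT93}, the expectation at time $u$ of any function bounded by $U$ is within $Ce^{-\gamma_0u}U(\theta)$ of its stationary mean. Apply this to $\hat F/\Phi$ and multiply by $\Phi$. Since $\Phi U\le2$, part~1 follows.

For part 2, start the gap process from the probability measure $\nu$ with density proportional to $\Phi^3$. By symmetry of the semigroup, its law at time $u$ on $\{u<\sigma\}$ is $e^{-5u/4}\nu$. So $\sigma$ is exponential with rate $5/4$ and independent of the exit point.

Near a face, use the coordinates $(d,\alpha,\beta)$, with $\alpha,\beta$ measured from the midpoint of the close pair. Let $\varphi$ be smooth, supported near a compact part of that face, and independent of $d$ for small $d$. Then $\cA\varphi$ is bounded, and Dynkin's formula gives
\[
\E_\nu\,\varphi(\theta(\sigma))=\tfrac45\,\nu\big((\cA+\tfrac54)\varphi\big).
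\]
Since $\sum_j(\partial_{\theta_j}d)^2=2$ and $\Phi^3\sim\omega d/2$, Green's formula gives
\[
\int\Phi^3\big(\cA+\tfrac54\big)\varphi=\frac34\cdot2\iint\varphi\,\Phi^2\partial_d\Phi\,\Big|_{d=0}=\frac14\iint\varphi\,\omega .
\]
By \eqref{eq:dyson}, the exit law has density $\frac3{10\pi}\omega$ on each face. By \eqref{eq:ints}, the four faces have total mass one. The probability of exiting elsewhere is a nonnegative $\cA$-harmonic function of the starting point with $\nu$-mean zero, so it vanishes identically.

Finally, $\E_\nu[e^{5\sigma/4};\sigma\le u]=5u/4$. By \eqref{eq:com}, the coefficient in the claimed formula is $\frac{64}{15\pi}\cdot\frac{2\pi}3\cdot\frac{5u}4\cdot\frac3{10\pi}=\frac{16u}{15\pi}$.
\end{proof}

\section{Spin-two states and the coefficient of the logarithm}

We treat two kinds of states at the origin. The first is $O^\delta$ from \eqref{eq:O}. The second is a rotating white hole. Let $K_\alpha\subset B_1$ be the closed ellipse whose complement is the image of $\{|w|>1/2\}$ under $w\mapsto w+e^{i\alpha}/(8w)$, and define
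\[
[H^\delta]_\bD=\frac8{\delta^2}\int_0^{2\pi}e^{-i\alpha}\,[\delta K_\alpha]_\bD\,\frac{\ud\alpha}{2\pi},\qquad \mu(H)=0 .
\]
In this section $X$ is $O$ or $H$, and $\mu=\mu(X)$. In both cases $[X^\delta]_\bD=\delta^{-2}[X^1]_{\bD/\delta}$. In a disk centered at $0$, the vector $[X^\delta]$ is a spin-two function of the marked angles.

For a marked domain containing $0$, let $\rho$ be its conformal radius at $0$. Let $g:D\to B_\rho$ be the conformal map with $g(0)=0$ and $g'(0)=1$, and let $\theta$ be the angles of the marked points of $g(\bD)$.

\subsection{Reduction to a disk}

\begin{lemma}\label{lem:distort}
Uniformly over marked domains with $\rho$ large enough,
\[
[X^1]_\bD=[X^1]_{g(\bD)}+\frac\mu6\{g,0\}\,\bP+\mathcal O(\rho^{-11/5}).
\]
\end{lemma}

\begin{proof}
By Koebe's theorem, $g(w)=w+\mathcal O(|w|^2/\rho)$ on $B_3$.

Suppose that $X=O$. By covariance, $[O^1]_\bD=[g_*O^1]_{g(\bD)}$, where $g_*O^1$ is the state with the transported test function. Since $f$ is smooth, the two test functions differ by $\mathcal O(1/\rho)$. Apply Lemma~\ref{lem:decouple} to their difference. As $\la O^1\ra_\C=0$ by rotation invariance, we obtain
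\[
[O^1]_\bD=[O^1]_{g(\bD)}+\la g_*O^1\ra_\C\,\bP+\mathcal O(\rho^{-1-6/5}).
\]
After composition with a M\"obius map, $g$ takes the form $w+\frac16\{g,0\}w^3+\mathcal O(\rho^{-3})$ on $B_3$, with $\{g,0\}=\mathcal O(\rho^{-2})$. This composition does not change the mean in the plane. Expand the transported test function to first order. The coefficient of $\frac16\{g,0\}$ in the mean is $\mu(O)$, by \eqref{eq:O}. The coefficient of its conjugate vanishes by rotation invariance. Hence
\begin{equation}\label{eq:mean}
\la g_*O^1\ra_\C=\frac{\mu}6\{g,0\}+\mathcal O(\rho^{-3}).
\end{equation}

Suppose that $X=H$. We have $[K_\alpha]_\bD=[g(K_\alpha)]_{g(\bD)}$, and $g(K_\alpha)$ lies between the ellipses $K^\pm=(1\pm C/\rho)K_\alpha$. If $K^+$ and $K^-$ give different outcomes, then four interfaces cross $B_\rho\setminus B_2$. In addition, a white path from $\partial B_2$ touches $K^+$, and a black path joining two boundary arcs passes between its endpoint and $K^-$. So one of $\mathcal O(\rho)$ disks of radius $C/\rho$ along $\partial K^-$ has three alternating arms to unit distance outside $K^-$. These two events depend on disjoint regions. By (P3), they both occur with probability at most $\rho^{-5/4-1+o(1)}$.
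\end{proof}

\subsection{Domains with at most four marked points}

If $N\le2$, there is only one outcome, because the number of spins is even. If $N=4$, there are three. Two of them are the link patterns $12|34$ and $23|41$ with all clusters even. In the third, the two black arcs lie in different clusters, both odd. In this order, $\bP=(P,1-P,0)$. Put $\bT=(\sT,-\sT,0)$ for $N=4$, and $\bT=0$ for $N\le2$.

\begin{proposition}\label{prop:log}
There are $\gamma\in(0,1/5)$, independent of $X$, and a bounded function $R_\infty$ of the angles and the boundary coloring with the following property. Uniformly for $N\le4$ and $\rho\ge C\delta$,
\begin{equation}\label{eq:exp}
[X^\delta]_\bD=\frac\mu6\{g,0\}\,\bP+\frac1{\rho^2}\Big(\frac{2\mu}5\log\frac\rho\delta\;\bT(\theta)+R_\infty(\theta)\Big)+\mathcal O\big(\delta^\gamma\rho^{-2-\gamma}\big).
\end{equation}
If $\mu=0$, then $R_\infty=0$ for $N\le2$, and each component of $R_\infty$ is a constant multiple of $\sT$ for $N=4$.
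\end{proposition}

\begin{proof}
Let $R(s,\theta)$ be $e^{2s}$ times the vector $[X^1]$ in the disk $B_{e^s}$ with marked angles $\theta$. It has spin two, and it is bounded for $s$ in any compact subset of $[1,\infty)$. By scaling and Lemma~\ref{lem:distort}, it suffices to prove that
\begin{equation}\label{eq:R}
R(s,\cdot)=\frac{2\mu}5\,s\,\bT+R_\infty+\mathcal O(e^{-\gamma s}).
\end{equation}
For $N=0$, rotation invariance gives $R=0$.

\medskip\noindent\textbf{Step 1: exploring the interfaces.}
Let $N\in\{2,4\}$, let $s$ be large and $u\in(0,1]$, and put $\tau=\sigma\wedge u$. We claim that
\begin{equation}\label{eq:duhamel}
R(s,\theta)=\E_\theta\Big[e^{2\tau}R(s-\tau,\theta(\tau))+\frac{2\mu}N\int_0^\tau e^{2v}(p_2\bP)(\theta(v))\,\ud v\Big]+\mathcal O(e^{-s/5}),
\end{equation}
uniformly in $\theta$ and $u$. At a collision, $R$ takes the limiting value given by (P1).

Grow the $N$ interfaces in cyclic order, each for a time $\epsilon'$, where time is the decrease in the logarithm of the conformal radius. Stop at time $u$, or earlier if a gap falls to $\epsilon$, and call the stopping time $\tau'$. By Koebe's theorem, the exploration does not meet $B_2$. No two marked points have been linked, so the map $\Gamma$ in (P2) is the identity.

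Rescale to the unit disk, and let $g_v$ be the radial Loewner maps, with $g_v'(0)=e^v$. While the $j$th interface grows, the Loewner vector field is $w+2\zeta_jw^2+2\zeta_j^2w^3+\cdots$. The chain rule for the Schwarzian gives
\[
\partial_v\{g_v,0\}=12\,e^{2v}\zeta_j^2 .
\]
Apply (P2), and then Lemma~\ref{lem:distort} once, in the final domain. This yields
\[
R(s,\theta)=\E\Big[e^{2\tau'}R(s-\tau',\theta(\tau'))+\frac\mu6\{g_{\tau'},0\}\,\bP(\theta(\tau'))\Big]+\mathcal O(e^{-s/5}),
\]
with an error uniform in $\epsilon$ and $\epsilon'$.

By (P4), the angles follow in turn the $N$ generators in the first sum of \eqref{eq:gen}. Their coefficients are smooth while all gaps are at least $\epsilon$. As $\epsilon'\to0$, the angles and the Schwarzian therefore converge in law to the diffusion with generator $\cA$ and to $\frac{12}N\int e^{2v}p_2\,\ud v$. Next let $\epsilon\to0$, using (P1) and, for $N=4$, the fact that only one gap closes. Since $\bP(\theta(v))$ is a bounded martingale, it can be moved inside the time integral. This proves \eqref{eq:duhamel}. The error term has spin two, because all the other terms do.

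\medskip\noindent\textbf{Step 2: two marked points.}
Here $q=(\zeta_1-\zeta_2)^2$. By \eqref{eq:q} and It\^o's formula, $\mu q/5$ satisfies \eqref{eq:duhamel} without error. Both $q$ and $R$ vanish at a collision, the latter by the case $N=0$. Put $Z(s)=R(s,\cdot)-\mu q/5$. Then \eqref{eq:com} gives
\[
\|Z(s)\|_\infty\le e^{-1}\|Z(s-1)\|_\infty+Ce^{-s/5}.
\]
Iterating, we obtain
\begin{equation}\label{eq:N2}
R(s,\theta)=\frac\mu5(\zeta_1-\zeta_2)^2+\mathcal O(e^{-s/5})\qquad(N=2).
\end{equation}

\medskip\noindent\textbf{Step 3: four marked points.}
Let $R_1$ be the first component of $R$, and put $Z(s)=R_1(s,\cdot)-\mu qP/5$. On the faces where points $2,3$ or points $4,1$ merge, both $R_1$ and $P$ vanish. On the face where $1,2$ merge, we have $P=1$ and
\[
q=(\zeta_3-\zeta_4)^2-4\zeta_1(\zeta_3+\zeta_4),
\]
while $R_1=\frac\mu5(\zeta_3-\zeta_4)^2+\mathcal O(e^{-s/5})$ by \eqref{eq:N2}. The face where $3,4$ merge is symmetric. So the boundary values of $Z(s)$ are $\frac{4\mu}5G+\mathcal O(e^{-s/5})$, where
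\[
G=\begin{cases}\zeta_1(\zeta_3+\zeta_4)&\text{if $1,2$ merge},\\ \zeta_3(\zeta_1+\zeta_2)&\text{if $3,4$ merge},\\ 0&\text{on the other two faces}.\end{cases}
\]
On the first two faces, $\hat G=2\cos\frac{\beta-\alpha}2$. Put $F_u(\theta)=\E_\theta[e^{2\sigma}G(\theta(\sigma));\sigma\le u]$. Lemma~\ref{lem:diff} and \eqref{eq:ints} give
\[
\Lambda(F_u)=\frac{16u}{15\pi}\cdot2\cdot\frac{15\pi}{16}=2u .
\]

Apply It\^o's formula to $e^{2v}(qP)(\theta(v))$. It is valid up to time $\tau$, since $qP$ and the right side of \eqref{eq:qP} are bounded. Multiply the result by $\mu/5$ and subtract it from \eqref{eq:duhamel}. The terms in $p_2P$ cancel. Since $Q_v\sT=\sT$, what remains is
\begin{equation}\label{eq:Z}
Z(s)=Q_uZ(s-u)+\frac{4\mu}5F_u-\frac{6\mu}5\,u\,\sT+\mathcal O(e^{-s/5}).
\end{equation}
Applying $\Lambda$, we find for all $u\in(0,1]$ that
\[
\Lambda(Z(s))-\Lambda(Z(s-u))=\Big(\frac85-\frac65\Big)\mu u+\mathcal O(e^{-s/5}).
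\]
Hence $\Lambda(Z(s))=\frac{2\mu}5s+\mathrm{const}+\mathcal O(e^{-s/5})$.

Write $F^\perp=F-\Lambda(F)\sT$. With $u=1$, equation \eqref{eq:Z} gives
\[
Z(s)^\perp=Q_1\big(Z(s-1)^\perp\big)+\frac{4\mu}5F_1^\perp+\mathcal O(e^{-s/5}).
\]
Iterate this and use part 1 of Lemma~\ref{lem:diff}. For any $\gamma<\min(\gamma_0,1/5)$,
\[
Z(s)^\perp=\frac{4\mu}5\sum_{k\ge0}Q_kF_1^\perp+\mathcal O(e^{-\gamma s}).
\]
This proves \eqref{eq:R} for the first component.

A cyclic shift of the labels exchanges $P$ with $1-P$ and $\sT$ with $-\sT$, which gives the second component. The third component has no source term in \eqref{eq:duhamel} and vanishes on all faces, so the same argument applies with $\mu$ replaced by $0$. The statement about $\mu=0$ follows from \eqref{eq:N2} and the last display.
\end{proof}

\section{Correlations of the stress tensor $T$ and its partner $t$}

\subsection{The stress tensor}

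\begin{lemma}\label{lem:T}
The states $H^\delta$ have a limit $T$, with $\|H^\delta-T\|_r\le C_r\delta^\gamma$ for every $r>0$ and all small $\delta$. This limit satisfies \eqref{eq:ward} when all the $X_i$ are spin fields.
\end{lemma}

\begin{proof}
We first show that $R_\infty=\bT$ for $X=H$. Take the unit disk with four fixed marked points. Put $\varepsilon=\delta^2e^{i\alpha}/8$, and let $k$ be the inverse of $w\mapsto w+\varepsilon/w$. It maps the exterior of $\delta K_\alpha$ onto the exterior of $\overline B_{\delta/2}$. Away from the origin, $k(w)=w-\varepsilon/w+\mathcal O(\delta^4)$. Let $\bD_\varepsilon$ be the marked domain bounded by $k(\partial B_1)$. Then
\[
[\delta K_\alpha]_{\bD_0}=[\overline B_{\delta/2}]_{\bD_\varepsilon}.
\]
This is conformal invariance in a doubly connected domain, which follows from the locality of $\mathrm{SLE}_6$ \cite{LSW01,Dub04}. Indeed, follow an interface until it decides the crossing, touches the hole or disconnects it. If the crossing is still undecided, the remaining domain is simply connected.

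The domain $D_\varepsilon$ is mapped onto $B_1$ by $w+\bar\varepsilon w^3+\mathcal O(\delta^4)$. Composing with $k$, we see that $\theta_j$ is shifted by $2\operatorname{Re}(i\varepsilon\zeta_j^2)+\mathcal O(\delta^4)$. By \eqref{eq:sT},
\[
[1]_{\bD_\varepsilon}=\bP+\varepsilon\bT+\bar\varepsilon\overline\bT+\mathcal O(\delta^4).
\]
Now compare the effect of the round hole, $[\overline B_{\delta/2}]-[1]$, in $\bD_\varepsilon$ and in $\bD_0$. A configuration contributes to the difference only if both the hole and the displacement of the boundary matter. The first requires four interfaces across $B_{1/2}\setminus B_\delta$. The second requires three boundary arms from one of $\mathcal O(\delta^{-2})$ disks of radius $C\delta^2$ along $\partial B_1$, or two arms near a marked point. By (P3) and independence, the difference is at most $\delta^{5/4+2+o(1)}=o(\delta^2)$.

The effect in $\bD_0$ does not depend on $\alpha$. Integrating against $e^{-i\alpha}$ therefore gives $[H^\delta]_{\bD_0}\to\bT$. By Proposition~\ref{prop:log},
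\begin{equation}\label{eq:H}
[H^\delta]_\bD=\rho^{-2}\,\bT(\theta)+\mathcal O(\delta^\gamma\rho^{-2-\gamma})\qquad(N\le4).
\end{equation}
For $\lambda\in[1,2]$, apply Lemma~\ref{lem:reduce} with $\beta=2+\gamma$ to a constant multiple of $\delta^2(H^{\lambda\delta}-H^\delta)$. It gives $\|H^{\lambda\delta}-H^\delta\|_r\le C\delta^\gamma r^{-2-\gamma}$. Summing over dyadic scales proves the convergence.

For the Ward identity, take $z=0$. Let $Y$ be a product of spin fields, integrated against a smooth test function with compact support away from $0$ and from the diagonals. The complement of an ellipse in the sphere is simply connected, so conformal covariance gives
\[
\la\,\delta K_\alpha\cdot Y\ra_\C=\la\,\overline B_{\delta/2}\cdot k_*Y\ra_\C .
\]
At the level of test functions, $k_*Y=Y+\varepsilon\cL_0Y+\bar\varepsilon\overline{\cL}_0Y+\mathcal O(\delta^4)$, where $\cL_0$ acts on each factor in turn. Integrating against $e^{-i\alpha}$, we obtain
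\[
\la H^\delta Y\ra_\C=\la\,\overline B_{\delta/2}\cdot\cL_0Y\ra_\C+\mathcal O(\delta^2).
\]
By (P3), the effect of the hole on the right side vanishes as $\delta\to0$.
\end{proof}

We shall see below that this $T$ is also the limit of the fields $T^\delta$ in \eqref{eq:Tt}.

\subsection{Mixed correlations of $t$, $T$ and $\psi$}

\begin{proof}[Proof of Theorem~\ref{thm:univ} and of parts 1 and 2 of Theorem~\ref{thm:main}]
The limits $a\to0$ exist by (P1), the lattice one-arm bound and dominated convergence. Write $\mu=\mu(O)$. For $\lambda\in[1,2]$, consider the state
\[
O^{\lambda\delta}-O^\delta+\frac{2\mu}5\log\lambda\;H^\delta .
\]
By \eqref{eq:exp} and \eqref{eq:H}, its vector is $\mathcal O(\delta^\gamma\rho^{-2-\gamma})$ when $N\le4$. By Lemma~\ref{lem:reduce}, its norm $\|\cdot\|_r$ is at most $C\delta^\gamma r^{-2-\gamma}$. Lemma~\ref{lem:T} lets us replace $H^\delta$ by $T$. Summing over dyadic scales shows that $O^\delta+\frac\mu5\log(\delta^2)\,T$ converges at rate $\delta^\gamma$ in every norm $\|\cdot\|_r$. This is \eqref{eq:univ} with $b=-5$.

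For $W=-96V$ we have $\mu(W)=-96h=-5=b$. Setting $t=\hat W$, we get
\begin{equation}\label{eq:W}
W^\delta=t+\log(\delta^2)\,T+\mathcal O(\delta^\gamma).
\end{equation}
Hence $T^\delta\to T$ and $t^\delta\to t$ in every norm $\|\cdot\|_r$, and likewise for their conjugates. By \eqref{eq:multi}, the correlation functions converge jointly in the $\delta_i$ and locally uniformly in the points. This proves part 1.

Let $g$ be as in part 2. The test function of the transported state $g_*O^\delta(z)$ differs from that of $g'(z)^2O^{|g'(z)|\delta}(g(z))$ by a relative error $\mathcal O(\delta)$. By Lemma~\ref{lem:decouple}, the difference of these states equals its mean in the plane, up to $\mathcal O(\delta^{-2+1+6/5})$ in norm. That mean is computed as in \eqref{eq:mean}. Thus
\[
g_*O^\delta(z)=g'(z)^2\,O^{|g'(z)|\delta}(g(z))+\frac\mu6\{g,z\}+\mathcal O(\delta^{1/5}).
\]
Take $O=W$, insert \eqref{eq:W}, and form the combinations \eqref{eq:Tt}. The states $g_*T^\delta(z)$ and $g_*t^\delta(z)$ then converge in norm to the right sides of \eqref{eq:cov}. Part 2 follows from the covariance of the spin correlation functions.

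For general $O$, the same computation gives
\[
\hat O(z)\mapsto g'(z)^2\Big(\hat O(g(z))+\frac\mu b\log|g'(z)|^2\;T(g(z))\Big)+\frac\mu6\{g,z\}.
\]
Both anomalous terms cancel in $\hat O-\frac\mu b\,t$.
\end{proof}

\begin{proof}[Proof of part 3 of Theorem~\ref{thm:main}]
Write $W^\delta(w)=\int f_\delta(y)\,\psi(w)\psi(w+y)\,\ud^2y$, where
\[
f_\delta(y)=\frac bh\,\delta^{-2}\chi(y/\delta)\,|y|^{4h}y^{-2}.
\]
After integration against a test function of the positions, a product of fields $\psi$, $W^\delta$ and $\overline W^\delta$ is a smeared product of spins. So Lemma~\ref{lem:T} applies to it, and it remains to compute the action of $\cL_z$ on $W^\delta$ and $\overline W^\delta$.

Put $v(w)=1/(z-w)$. Integration by parts in $y$ gives
\[
\cL_zW^\delta(w)=v(w)\,\partial W^\delta(w)+\int\tilde f(y)\,\psi(w)\psi(w+y)\,\ud^2y,
\]
where
\[
\tilde f=-\partial_y\big((v(w+y)-v(w))f_\delta\big)+h\big(v'(w)+v'(w+y)\big)f_\delta .
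\]
The linear part of $v$ at $w$ contributes
\[
v'(w)\big(-\partial_y(yf_\delta)+2hf_\delta\big)=v'(w)\big(2f_\delta+\tfrac12\delta\partial_\delta f_\delta\big).
\]
The rest of $\tilde f$ is smaller by a factor $\delta$. By Lemma~\ref{lem:decouple}, the corresponding state may be replaced by its mean in the plane, with error $\mathcal O(\delta^{1/5})$. This mean is
\[
b\int\delta^{-2}\chi(y/\delta)\,y^{-2}\Big(v'(w)+v'(w+y)-2\,\frac{v(w+y)-v(w)}y\Big)\ud^2y=\frac b6\,v'''(w).
\]
For $\overline W^\delta$, the same calculation has no term $2f_\delta$, and the mean vanishes by rotation symmetry. We have shown that
\begin{align*}
\cL_zW^\delta&=v\,\partial W^\delta+v'\big(2W^\delta+\tfrac12\delta\partial_\delta W^\delta\big)+\tfrac b6v'''+\mathcal O(\delta^{1/5}),\\
\cL_z\overline W^\delta&=v\,\partial\overline W^\delta+\tfrac12v'\,\delta\partial_\delta\overline W^\delta+\mathcal O(\delta^{1/5}).
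\end{align*}

The field $\delta\partial_\delta W^\delta$ has the form \eqref{eq:O} with $\mu=0$, because its radial kernel has integral zero. By the previous proof, it converges in norm at rate $\delta^\gamma$. Integrating against $\ud\delta/\delta$ over a dyadic interval and using \eqref{eq:W} identifies the limit as $2T$.

Now form the combinations \eqref{eq:Tt}, with the same $\delta$ at every point, and let $\delta\to0$. The error terms are positive powers of $\delta$ times powers of $\log\delta$, so they vanish. We obtain
\[
\cL_zT=v\,\partial T+2v'T,\qquad
\cL_zt=v\,\partial t+v'(2t+T)+\tfrac b6v''',\qquad
\cL_z\bar T=v\,\partial\bar T,\qquad
\cL_z\bar t=v\,\partial\bar t+v'\bar T .
\]
Since $v'=(z-w)^{-2}$ and $v'''=6(z-w)^{-4}$, this is \eqref{eq:ward}.
\end{proof}

\end{document}
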